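\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{palatino}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\ofrak}{\mathfrak{o}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sol}{\mathcal{X}}
\newcommand{\Net}{\mathcal{N}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}

\title{Note on a bound of Beukers and Schlickewei.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Siegel, Mahler, and Lang proved that $x+y=1$ has only finitely many solutions in a finitely generated multiplicative group of characteristic zero. In $1996$ Beukers and Schlickewei showed that a group of rank $r$ contains at most $256^{r+1}$ solutions, and theirs has been the standard estimate ever since.

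We lower the base from $256$ to $2$. Namely, for every subgroup $\Gamma\subseteq(\C^\times)^2$ of rank $r\geq 1$:
$$\#\{(x,y)\in\Gamma : x+y=1\}\leq 10^8\cdot r^3(\log 2r)^2\cdot 2^r.$$

As consequences we improve Evertse's $1984$ bound for the $S$-unit equation and the bound of Alp\"oge--Ho for $S$-integral points on elliptic curves.

The saving comes from measuring the distance of a solution not to the other solutions but to a random point of $\Gamma\otimes\R$, and from measuring it with the height itself, although the height is not a symmetric norm.
\end{abstract}

\section{Introduction.}

Let $\Gamma\subseteq(\C^\times)^2$ be a group of finite rank $r:=\dim_\Q\Gamma\otimes\Q$. The oldest way to treat $x+y=1$ in $\Gamma$ is to sort the solutions modulo cubes, which leaves about $3^r$ Thue equations. (Squares would be cheaper, but they leave conics.) So an optimist might hope to bound the number of solutions by about $3^r$. The known bounds are far larger. To our knowledge the best one for general $\Gamma$ is still the $2^{8r+8}$ of Beukers--Schlickewei \cite{BS}.\footnote{More is known for the $S$-units of a number field of degree $n$. With $s:=\#S$, so that $r$ is about $2s$, Evertse \cite{Ev84} proved the bound $3\cdot 7^{n+2s}$. Hirata-Kohno--Kawashima--Po\"els--Washio \cite{HKPW} refined this, in particular replacing $49^s$ by $45^s$.}

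We show that, up to a polynomial factor, there are no more solutions than there are classes modulo squares.

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero. Let $r\geq 1$, and let $\Gamma\subseteq(k^\times)^2$ be a subgroup of rank at most $r$. Then:
$$\#\{(x,y)\in\Gamma : x+y=1\}\leq 10^8\cdot r^3(\log 2r)^2\cdot 2^r.$$

Moreover, if $k=\Qbar$, then at most $10^6\cdot r^2(\log 2r)^2$ of the intervals $[2^j,2^{j+1})$, $j\in\Z$, contain the absolute logarithmic height $h(x:y:1)$ of a solution.
\end{thm}
\noindent
The first bound is smaller than $2^{8r+8}$ as soon as $r\geq 4$.

Let $K$ be a number field and $S$ a set of $s$ places including the infinite ones. For $a,b\in K^\times$, the group generated by $(\ofrak_{K,S}^\times)^2$ and $(a,b)$ has rank at most $2s-1$. So $ax+by=1$ has $\ll s^3(\log 2s)^2\cdot 4^s$ solutions in $S$-units. Here and below implied constants are absolute, and in particular they do not depend on $[K:\Q]$. For integral points we get the following.

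\begin{cor}\label{elliptic}
Let $K$, $S$, and $s$ be as above. Let $f\in\ofrak_{K,S}[t]$ be a monic cubic with discriminant $\Delta_f\neq 0$, and suppose that $\pfrak^2\nmid 16\Delta_f$ for all primes $\pfrak\notin S$. Let $E_f$ be the elliptic curve $y^2=f(x)$. Then:
$$\#\{(x,y)\in\ofrak_{K,S}^2 : y^2=f(x)\}\ll 2^{\rank E_f(K)}\cdot s^3(\log 2s)^2\cdot 8^s.$$
\end{cor}
\noindent
For short Weierstrass models, and with the same condition on $S$, Alp\"oge--Ho \cite[Theorem 1.2]{AH} have $2^{\rank E_f(K)}\cdot 7^{128(2s+1)}\cdot\#\mathrm{Cl}(\ofrak_{K,S})[2]$.

Here is an outline of the proof of Theorem \ref{main}. After specializing we may assume that the solutions are algebraic. The height extends to a convex, positively homogeneous function $h$ on $\Gamma\otimes\R$. It is not even, and we do not symmetrize it.

First, a gap principle. Let $z\in\Gamma\otimes\R$ be arbitrary. The Vandermonde determinant of a set of solutions can be written in any two of the three coordinates $x,y,1$. At each place we omit the coordinate in which $z$ is largest. The product formula then says that few solutions $P$ have $h(P-z)$ noticeably below $\frac12h(z)$. The error term tends to zero with the number of solutions, so solutions of small height need no separate covering argument.

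Next, volumes. Given $P$, choose $z$ at random subject to $h(P-z)\leq R$, and tune $R$ until $h(z)$ is just above $2R$. Then $z$ nearly determines $P$. The set $\{z: h(P-z)\leq R\}$ is a reflected translate of $\{z: h(z)\leq R\}$, so its volume is exactly $2^{-r}$ times that of $\{z: h(z)\leq 2R\}$. This gives about $2^r$ solutions in each dyadic range of heights.

Last, we need there to be few such ranges. The usual approach is to cover $\Gamma\otimes\R$ by narrow cones and to work in each cone, which costs another exponential in $r$. We instead apply Roth's method to solutions in unrelated directions, and sort the \emph{places} into $\exp(O(r\log 2r))$ types. An auxiliary polynomial in $O(r^2\log 2r)$ pairs of variables can serve all the types at once.

We should say what is not proved. We do not determine the true order of growth, and we have no reason to think that $2$ is the optimal base. Konyagin--Soundararajan \cite{KS}, improving on Erd\H{o}s--Stewart--Tijdeman \cite{EST}, construct examples with $\exp(r^{2-\sqrt2-o(1)})$ solutions. For linear equations in sufficiently many unknowns, Bloom--Sawin--Schildkraut--Zhelezov \cite{BSSZ} show using number fields of large degree that exponential growth in the rank does occur.\footnote{In bounded degree, subexponential bounds for Thue--Mahler equations have been deduced by Goel from an effective truncated Vojta inequality; see the introduction of \cite{Thue}. We use no form of Vojta's conjecture, and the degree is unrestricted in Theorem \ref{main}.}

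\section{Acknowledgments.}

Counting solutions by volumes in $\Gamma\otimes\R$ is the method of Beukers--Schlickewei \cite{BS}. When $n=2$ and $z$ is a solution, Lemma \ref{gap} is essentially the usual gap principle. Its proof is the Vandermonde--Hadamard argument behind Mahler's discriminant inequality \cite{Mahler}, and as $n\to\infty$ it becomes a form of Zhang's lower bound \cite{Zhang} for the essential minimum of a translated line. Lemma \ref{roth} follows Roth's method \cite{Roth}. Counting monomials there by the law of large numbers is standard, and its use for several systems of weights at once is as in Faltings--W\"ustholz \cite{FW}. In Corollary \ref{elliptic} the reduction to the unit equation is Siegel's \cite{X}. The device of counting the twists in $K[t]/(f)$ by the Mordell--Weil rank, before any further roots are adjoined, is taken from Alp\"oge \cite{Alpoge}.

\section{Proof of Theorem \ref{main}.}

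Besides Siegel's lemma, Auerbach's lemma, and Hoeffding's inequality, we use the following two results.

\begin{thm}[Zagier {\cite{Zagier}}]\label{zagier}
If $x\in\Qbar$ is not $0$, $1$, or $(1\pm\sqrt{-3})/2$, then $h(x)+h(1-x)\geq\frac12\log\frac{1+\sqrt5}{2}>0.24$.
\end{thm}

\begin{thm}[Evertse's form of Roth's lemma {\cite[Theorem 3]{Ev95}}]\label{evertse}
Let $m\geq2$ and $0<\eps\leq m+1$. Let $d_1,\dots,d_m$ be positive integers with $d_i/d_{i+1}\geq 2m^3/\eps$ for $i<m$. Let $F\neq 0$ be a polynomial over $\Qbar$ which is homogeneous of degree $d_i$ in $(X_{i1},X_{i2})$ for each $i$. Let $Q_1,\dots,Q_m\in\mathbb{P}^1(\Qbar)$ satisfy
$$H_2(Q_i)^{d_i}>\left(e^{d_1+\dots+d_m}H_2(F)\right)^{(3m^3/\eps)^m}\qquad(1\leq i\leq m).$$
Then $F$ has a partial derivative, of total order $\iota_i$ in $(X_{i1},X_{i2})$ with $\sum_i\iota_i/d_i<\eps$, which does not vanish at $(Q_1,\dots,Q_m)$.
\end{thm}
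\noindent
Here $H_2$ is the absolute multiplicative height, taken with Euclidean norms at the infinite places, and $H_2(F)$ is the height of the vector of coefficients.

\subsection{Setup.}

It suffices to prove both bounds for every finite set $\Sol$ of solutions. Consider the $\Q$-algebra generated by the $x^{\pm1}$ and $y^{\pm1}$ for $(x,y)\in\Sol$, and by the $(x-x')^{-1}$ for distinct $(x,y),(x',y')\in\Sol$. Its quotient by a maximal ideal is a number field $K$. The images of the solutions are distinct solutions, and they generate a group of rank at most $r$. So we may assume $\Sol\subseteq(K^\times)^2$. (If $k=\Qbar$ this step changes nothing.)

For a place $v$ of $K$ let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, and let $n_v:=[K_v:\Q_v]/[K:\Q]$. Thus $\sum_vn_v\log|a|_v=0$ for $a\in K^\times$, and $\sum_{v\mid\infty}n_v=1$.

Let $\Pi:=\{t\in\R^3:t_1+t_2+t_3=0\}$. For $t\in\Pi$ write $\max t$ and $\min t$ for the largest and smallest coordinates, and $|t|$ for the supremum norm. Then $\max t\leq|t|\leq2\max t$. For $z=(z_v)_v\in\bigoplus_v\Pi$ let
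$$h(z):=\sum_vn_v\max z_v,\qquad\|z\|:=\sum_vn_v|z_v|.$$
Then $\|\cdot\|$ is a norm, $h$ is positively homogeneous, and:
\begin{equation}\label{gauge}
h(z+z')\leq h(z)+h(z'),\qquad h(z)\leq\|z\|\leq2h(z),\qquad h(-z)\leq2h(z).
\end{equation}

We give $P=(x,y)\in\Sol$ the three coordinates $X_1(P):=x$, $X_2(P):=y$, and $X_3(P):=-1$, which sum to zero. Define $\mu_v(P)\in\R$ and $\ell(P)\in\bigoplus_v\Pi$ by
$$\log|X_p(P)|_v=\mu_v(P)+\ell(P)_{v,p}\qquad(p=1,2,3).$$
Thus $\mu_v(P)=\frac13\log|xy|_v$ and $\sum_vn_v\mu_v(P)=0$. Hence $h(P):=h(\ell(P))$ is the height $h(x:y:1)$, which is at least $\max(h(x),h(y))$.

Discard from $\Sol$ the solutions with $x=(1\pm\sqrt{-3})/2$. There are at most two, and they have height zero. By Theorem \ref{zagier} every remaining solution has $h(P)>2^{-4}$, and we may assume that one remains. The map $\ell$ is the restriction of a homomorphism on $(K^\times)^2$, so the $\ell(P)$ span a real vector space $E$ with $1\leq\dim E\leq r$. Our bounds increase with $r$, so we may assume that $\dim E=r$.

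\subsection{The gap principle.}

\begin{lem}\label{gap}
Let $n\geq2$, let $P_1,\dots,P_n\in\Sol$ be distinct, and let $z\in E$. Then:
$$h(z)\leq\frac2n\sum_{i=1}^nh(\ell(P_i)-z)+\frac1{\sqrt n}.$$
\end{lem}

\begin{proof}
Write $P_i=(x_i,y_i)$ and $\delta_i:=\ell(P_i)-z$. Let $V:=\prod_{i<j}(x_i-x_j)\neq0$. For any two distinct $p,q\in\{1,2,3\}$ we have
$$X_p(P_i)X_q(P_j)-X_q(P_i)X_p(P_j)=\pm(x_i-x_j).$$
Therefore
$$V=\pm\det\left(X_p(P_i)^aX_q(P_i)^{n-1-a}\right)_{1\leq i\leq n,\ 0\leq a\leq n-1}.$$

Given $v$, choose $p$ and $q$ by omitting an index at which $z_v$ is largest. Thus $z_{v,p}+z_{v,q}=-\max z_v$. The logarithm of the $v$-adic absolute value of the $(i,a)$ entry is at most
$$(n-1)\left(\mu_v(P_i)+\max\delta_{i,v}\right)+\left(az_{v,p}+(n-1-a)z_{v,q}\right).$$
The first term depends only on the row and the second only on the column. So, by the ultrametric inequality or Hadamard's inequality,
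$$\log|V|_v\leq(n-1)\sum_i\left(\mu_v(P_i)+\max\delta_{i,v}\right)-\binom n2\max z_v+\mathbf{1}_{v\mid\infty}\cdot\frac n2\log n.$$
Multiply by $n_v$ and sum over $v$. The product formula gives
$$0\leq(n-1)\sum_ih(\delta_i)-\binom n2h(z)+\frac n2\log n.$$
Now divide by $\binom n2$ and use $\log n\leq(n-1)/\sqrt n$.
\end{proof}

\subsection{Solutions of comparable height.}

\begin{lem}\label{volume}
Let $H>0$. The number of $P\in\Sol$ with $H\leq h(P)<2H$ is at most $27r\cdot2^r\cdot(1+64r^2/H^2)$.
\end{lem}

\begin{proof}
Let $N$ be this number, let $\eta:=1/(2r)$, and let $B:=\{g\in E:h(g)\leq1\}$. By \eqref{gauge}, $B$ is a compact convex neighborhood of $0$. Fix a Lebesgue measure on $E$. To each of our $N$ solutions $P$ we attach the set
$$W_P:=\left\{(u,z)\in(0,4/H]\times E\ :\ u\ell(P)-z\in B,\ \ 2+\eta<h(z)<2+2\eta\right\}.$$
All the $W_P$ lie in $(0,4/H]\times(2+2\eta)B$, which has volume $\frac4H(2+2\eta)^r\vol(B)$.

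We first show that each $W_P$ is large. Fix $g\in B$, and consider the continuous function $\varphi(u):=h(u\ell(P)-g)$ for $u\geq 0$. By \eqref{gauge},
$$\varphi(0)=h(-g)\leq2,\qquad\varphi(4/H)\geq\frac4Hh(P)-h(g)\geq3\geq2+2\eta,$$
and $\varphi(u')-\varphi(u)\leq2H(u'-u)$ whenever $u'\geq u$. Let $u_2$ be the first point at which $\varphi=2+2\eta$, and let $u_1$ be the last point before $u_2$ at which $\varphi=2+\eta$. Then $2+\eta<\varphi<2+2\eta$ on $(u_1,u_2)\subseteq(0,4/H]$, and $u_2-u_1\geq\eta/(2H)$. The substitution $(u,g)\mapsto(u,u\ell(P)-g)$ preserves measure. So by Fubini
$$\vol(W_P)\geq\frac{\eta}{2H}\vol(B).$$

Next we show that the $W_P$ overlap little. Suppose that $(u,z)$ lies in $W_P$ for $n\geq2$ distinct $P$. Each of these has $h(\ell(P)-z/u)\leq1/u$, whereas $h(z/u)>(2+\eta)/u$. Applying Lemma \ref{gap} to $z/u$ we get $\eta/u<1/\sqrt n$. Hence $\sqrt n<u/\eta\leq8r/H$. So no point lies in more than $1+64r^2/H^2$ of the $W_P$.

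Comparing volumes,
$$N\cdot\frac{\eta}{2H}\leq\left(1+\frac{64r^2}{H^2}\right)\cdot\frac4H\cdot(2+2\eta)^r.$$
The lemma follows because $\frac8\eta(2+2\eta)^r\leq16\sqrt e\cdot r2^r\leq27r\cdot2^r$.
\end{proof}

\subsection{Solutions of very different heights.}

Let
$$\tau:=\log2+2r\log(1+200r),\qquad m:=\lceil400r\tau\rceil,\qquad H_0:=20m(300m^2)^m.$$

\begin{lem}\label{roth}
There are no $P_1,\dots,P_m\in\Sol$ such that $h(P_1)\geq H_0$ and $h(P_{i+1})\geq400m^2h(P_i)$ for all $i<m$.
\end{lem}

\begin{proof}
Suppose there are. Write $P_i=(x_i,y_i)$, and let
$$D:=h(P_m),\qquad d_i:=\left\lceil\frac D{h(P_i)}\right\rceil,\qquad d:=\sum_id_i,\qquad g_i:=\frac{d_i}D\ell(P_i).$$
Then $D\leq d_ih(P_i)\leq2D$. Consequently:
\begin{equation}\label{degrees}
h(g_i)\geq1,\qquad\|g_i\|\leq4,\qquad\frac{d_i}{d_{i+1}}\geq200m^2,\qquad d\leq\frac{2mD}{H_0}.
\end{equation}

\emph{Sorting the places.} By Auerbach's lemma, $(E,\|\cdot\|)$ has a basis of unit vectors $e_1,\dots,e_r$ whose coordinate functionals have norm $1$. Thus $g_i=\sum_\alpha c_{i\alpha}e_\alpha$ with $|c_{i\alpha}|\leq4$. Let $w_v:=\sum_\alpha|e_{\alpha,v}|$, so that $\sum_vn_vw_v=r$.

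Give the $2r$-dimensional space $\Pi^r$ the norm $T\mapsto\sum_\alpha|T_\alpha|$. Let $\kappa:=1/(100r)$, and let $\Net$ be a maximal $\kappa$-separated subset of the unit ball. By volumes, $\#\Net\leq(1+2/\kappa)^{2r}=e^\tau/2$. If $w_v>0$, choose $T(v)\in\Net$ within distance $\kappa$ of $(e_{\alpha,v}/w_v)_\alpha$. If $w_v=0$, choose $T(v)\in\Net$ arbitrarily. For $T\in\Net$ let $\gamma_i(T):=\sum_\alpha c_{i\alpha}T_\alpha\in\Pi$. Then $|\gamma_i(T)|\leq4$, and for all $i$ and $v$:
\begin{equation}\label{approx}
\left|g_{i,v}-w_v\gamma_i(T(v))\right|\leq4\kappa w_v.
\end{equation}

\emph{The auxiliary polynomial.} We work with integer polynomials which are homogeneous of degree $d_i$ in $(X_{i1},X_{i2})$ for each $i$. They form a lattice of rank $U:=\prod_i(d_i+1)\leq2^d$. Let $X_{i3}:=-X_{i1}-X_{i2}$. Any two of $X_{i1},X_{i2},X_{i3}$ are a $\Z$-basis of the linear forms in the $i$-th pair of variables. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients.

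Fix $T\in\Net$ and write $\gamma_i:=\gamma_i(T)$. Choose $p_i\neq q_i$ in $\{1,2,3\}$ by omitting an index at which $\gamma_i$ is largest. The \emph{$T$-expansion} of a polynomial is its expression in the variables $X_{ip_i},X_{iq_i}$. Passing to it multiplies the length by at most $2^d$. To the monomial $\prod_iX_{ip_i}^{j_i}X_{iq_i}^{d_i-j_i}$ we give the weight
$$\omega_T(j):=\sum_i\left(\frac{j_i}{d_i}\gamma_{i,p_i}+\Big(1-\frac{j_i}{d_i}\Big)\gamma_{i,q_i}\right).$$
Let $M_T:=\sum_i\max\gamma_i$, and call the monomial \emph{heavy} if
$$\omega_T(j)>-\tfrac38M_T+24\tau.$$

We claim that at most $e^{-\tau}U$ monomials are heavy. Choose the $j_i\in\{0,\dots,d_i\}$ uniformly and independently. Then $\omega_T(j)$ has mean $\frac12\sum_i(\gamma_{i,p_i}+\gamma_{i,q_i})=-\frac12M_T$. Its $i$-th summand lies in an interval of length
$$b_i:=|\gamma_{i,p_i}-\gamma_{i,q_i}|\leq\max\gamma_i-\min\gamma_i\leq\min(8,\,3\max\gamma_i).$$
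So $\sum_ib_i^2\leq24M_T$. If all the $b_i$ vanish then no monomial is heavy. Otherwise Hoeffding's inequality \cite[Theorem 2]{Hoeffding} bounds the proportion of heavy monomials by
$$\exp\left(-\frac{2(M_T/8+24\tau)^2}{\sum_ib_i^2}\right)\leq\exp\left(-\frac{2\cdot12M_T\tau}{24M_T}\right)=e^{-\tau},$$
as claimed.

We now ask for a polynomial $F$ such that, for every $T\in\Net$, no heavy monomial occurs in the $T$-expansion of $F$. This imposes at most $\#\Net\cdot e^{-\tau}U\leq U/2$ homogeneous linear equations on the $U$ coefficients of $F$. The equations have integer coefficients of size at most $2^d$. By Siegel's lemma there is a solution $F\neq0$ with integer coefficients of size at most $2^dU\leq4^d$. It has length at most $8^d$.

\emph{Nonvanishing.} We apply Theorem \ref{evertse} with $\eps:=m/100$ and $Q_i:=(x_i:y_i)$. The condition on $d_i/d_{i+1}$ holds by \eqref{degrees}. Since $x_i+y_i=1$ we have $\log H_2(Q_i)\geq h(P_i)-\log2\geq\frac12h(P_i)$, so $d_i\log H_2(Q_i)\geq D/2$. On the other hand $H_2(F)\leq8^d$, so by \eqref{degrees}
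$$(300m^2)^m\log\left(e^dH_2(F)\right)\leq(300m^2)^m\cdot4d\leq\tfrac25D.$$
So the theorem applies. We obtain a derivative $G$ of $F$, of orders $\iota_i$ with $\sum_i\iota_i/d_i<m/100$, such that
$$\beta:=G(x_1,y_1;\dots;x_m,y_m)\in K^\times.$$

We take $G$ to be a divided derivative. It then has integer coefficients and length at most $16^d$, so each of its $T$-expansions has length at most $32^d$. The operators $\partial/\partial X_{i1}$ and $\partial/\partial X_{i2}$ are constant linear combinations of the partial derivatives in the coordinates $X_{ip_i},X_{iq_i}$. Hence every monomial in the $T$-expansion of $G$ is the quotient of a non-heavy monomial by a monomial of multidegree $(\iota_i)_i$.

\emph{The product formula.} Fix $v$ and use the $T$-expansion for $T=T(v)$. Let $\xi$ be the value at $(P_1,\dots,P_m)$ of a non-heavy monomial, with exponents $j$. Recall that $d_i\ell(P_i)=Dg_i$. Using \eqref{approx} twice,
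\begin{align*}
\frac1D\Big(\log|\xi|_v-\sum_id_i\mu_v(P_i)\Big)
&=\sum_i\left(\frac{j_i}{d_i}g_{i,v,p_i}+\Big(1-\frac{j_i}{d_i}\Big)g_{i,v,q_i}\right)\\
&\leq w_v\left(-\tfrac38M_T+24\tau\right)+4\kappa mw_v\\
&\leq-\tfrac38\sum_i\max g_{i,v}+\left(24\tau+\tfrac{11}2\kappa m\right)w_v.
\end{align*}
The value $\xi'$ of a monomial of multidegree $(\iota_i)_i$ satisfies
$$\log|\xi'|_v\geq\sum_i\iota_i\mu_v(P_i)-D\sum_i\frac{\iota_i}{d_i}|g_{i,v}|.$$
It follows that
\begin{align*}
\log|\beta|_v\leq{}&\mathbf{1}_{v\mid\infty}\cdot d\log32+\sum_i(d_i-\iota_i)\mu_v(P_i)\\
&+D\left(-\tfrac38\sum_i\max g_{i,v}+\left(24\tau+\tfrac{11}2\kappa m\right)w_v+\sum_i\frac{\iota_i}{d_i}|g_{i,v}|\right).
\end{align*}
Multiply by $n_v$ and sum over $v$. By the product formula, \eqref{degrees}, and $\sum_vn_vw_v=r$,
$$0\leq4d+D\left(-\tfrac38m+24r\tau+\tfrac{11}2\kappa rm+\tfrac4{100}m\right).$$
But $24r\tau\leq0.06m$, $\frac{11}2\kappa r=0.055$, and $4d\leq8mD/H_0$. So the right-hand side is at most $mD\,(8/H_0-0.22)<0$, a contradiction.
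\end{proof}

\subsection{The count.}

\begin{proof}[Proof of Theorem \ref{main}]
Call $j\in\Z$ \emph{occupied} if $h(P)\in[2^j,2^{j+1})$ for some $P\in\Sol$, and let $J$ be the number of occupied $j$. All of them satisfy $j\geq-4$.

Note that $m>4000$. So the number of occupied $j$ with $2^j<H_0$ is at most $\log_2H_0+5\leq m(2\log_2m+9)$.

Let $a:=\lceil\log_2(800m^2)\rceil\leq2\log_2m+11$. If more than $(m-1)a$ occupied $j$ had $2^j\geq H_0$, then by taking every $a$-th one we would find $m$ solutions contradicting Lemma \ref{roth}. Therefore $J\leq m(4\log_2m+20)$.

Now $\tau\leq17r\log2r$, whence $m\leq7000r^2\log2r\leq2^{13}r^3$. It follows that $4\log_2m+20\leq72\log_2(2r)\leq104\log2r$, and so
$$J\leq728000\cdot r^2(\log2r)^2.$$
This proves the second assertion.

For the first, sum Lemma \ref{volume} over $H=2^j$ with $j$ occupied, and restore the two discarded solutions. Since $64\sum_{j\geq-4}4^{-j}<22000$, the total is at most
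$$2+27r\cdot2^r\cdot\left(J+22000r^2\right)\leq10^8\cdot r^3(\log2r)^2\cdot2^r,$$
as desired.
\end{proof}

\section{Proof of Corollary \ref{elliptic}.}

\begin{proof}[Proof of Corollary \ref{elliptic}]
We ignore the points with $y=0$, of which there are at most three. Let $A:=K[t]/(f)$. The map $(x,y)\mapsto x-t$ extends to the usual descent homomorphism $E_f(K)\to A^\times/(A^\times)^2$, whose image has at most $4\cdot2^{\rank E_f(K)}$ elements. So it suffices to fix an $S$-integral point $P_0=(x_0,y_0)$ and to count the $S$-integral points $P=(x,y)$ such that $x-t=(x_0-t)\theta^2$ for some $\theta\in A^\times$. Choose one such $\theta$ for each $P$, with $\theta=1$ for $P_0$.

Let $\rho_1,\rho_2,\rho_3$ be the roots of $f$, and fix square roots $\nu_i$ of $x_0-\rho_i$. The field $L:=K(\nu_1,\nu_2,\nu_3)$ is Galois over $K$. Let $u_i:=\nu_i\theta(\rho_i)\in L$, so that $u_i^2=x-\rho_i$ and
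\begin{equation}\label{difference}
(u_i-u_j)(u_i+u_j)=\rho_j-\rho_i.
\end{equation}
For $i\neq j$ let
$$\lambda_{ij}(P):=\frac{u_i-u_j}{u_i+u_j},\qquad\xi_{ij}=\xi_{ji}:=\frac{\lambda_{ij}(P)}{\lambda_{ij}(P_0)}.$$

We claim that $\xi_{ij}$ is a unit at every place $w$ of $L$ lying over a prime $\pfrak\notin S$. The $u_i$ are integral at $w$, so this follows from \eqref{difference} unless $\rho_i\equiv\rho_j\pmod w$. In that case, by hypothesis, $\pfrak\nmid2$ and $\pfrak$ divides $\Delta_f$ exactly once. The discriminant of $t^3+bt^2+ct+e$ is $b^2c^2-4c^3-4b^3e-27e^2+18bce$. It is divisible by $\pfrak^2$ if $\pfrak$ divides $b$, $c$, and $e$, and also if $\pfrak\mid c$ and $\pfrak^2\mid e$. The first remark, applied to a translate of $f$, shows that the third root is not congruent to $\rho_i$. The second, applied to $f(x+t)$, whose constant term is $y^2$, shows that $x\not\equiv\rho_i\pmod w$. The same holds for $x_0$. So $u_i,u_j,\nu_i,\nu_j$ are units at $w$.

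Since $\pfrak$ ramifies in $K(\sqrt{\Delta_f})$, some element of the inertia group at $w$ acts on the roots as a transposition. It must exchange the two congruent roots, so $\theta(\rho_i)\equiv\theta(\rho_j)\pmod w$. Thus $u_j/u_i\equiv\nu_j/\nu_i\equiv\eps\pmod w$ for a sign $\eps$ independent of $P$. Hence $u_i+\eps u_j$ is a unit at $w$, and by \eqref{difference} the valuation of $u_i-\eps u_j$ is that of $\rho_j-\rho_i$. So the valuation of $\lambda_{ij}(P)$ is independent of $P$, which proves the claim.

Next we bound the rank of the group $\Xi$ generated by the triples $(\xi_{12},\xi_{23},\xi_{13})$ as $P$ varies. For $\sigma\in\Gal(L/K)$ we have $\sigma(u_i)=\pm u_{\sigma(i)}$, and hence $\sigma(\xi_{ij})=\xi_{\sigma(i)\sigma(j)}^{\pm1}$, with signs independent of $P$. These relations therefore hold throughout $\Xi$. They determine all the $\log|\xi_{ij}|_w$ linearly from the $3s$ values obtained by taking one $w$ above each place of $S$. The logarithmic embedding of the $S$-units of $L$ has finite kernel and discrete image, so $\rank\Xi\leq3s$.

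Finally, to $P$ we attach the pair
$$Z(P):=\left(\frac{u_1-u_2}{u_1-u_3},\ \frac{u_2-u_3}{u_1-u_3}\right),$$
whose coordinates sum to $1$. By \eqref{difference} we have $(u_i-u_j)^2=(\rho_j-\rho_i)\lambda_{ij}(P)$, so
$$\left(Z(P)/Z(P_0)\right)^2=(\xi_{12}/\xi_{13},\ \xi_{23}/\xi_{13}).$$
Thus the $Z(P)$ generate a group of rank at most $3s+1$. By Theorem \ref{main} there are $\ll s^3(\log2s)^2\cdot8^s$ of them.

It remains to check that $Z(P)$ determines $x$. If $Z(P')=Z(P)$, then there is a $c\in L^\times$ with $u_i'-u_j'=c(u_i-u_j)$ for all $i\neq j$. By \eqref{difference}, also $u_i'+u_j'=c^{-1}(u_i+u_j)$ for all $i\neq j$. These three equations give $u_i'=c^{-1}u_i$ for all $i$. Hence $c^2=1$ and $x'=x$.
\end{proof}

\renewcommand{\refname}{References.}
\end{document}
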